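\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bf Entropy inequalities in the vanishing viscosity limit\\
of the isentropic Navier--Stokes equations\\[3pt]
with large data in one dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\footnotesize{\bf Abstract.}
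We study the limit $\ep\to0$ in the system
\[
\pa_t\rho+\pa_x(\rho u)=0,\qquad
\pa_t(\rho u)+\pa_x(\rho u^2+\kappa\rho^\gamma)=\ep\pa_x^2u,\qquad\gamma>1.
\]
For large data of finite energy, Chen and Perepelitsa obtained convergence to a weak solution of the isentropic Euler equations which satisfies the energy inequality. The other convex entropies are not dissipated pointwise by this viscosity. We prove that the limit nevertheless satisfies the entropy inequality for every convex weak entropy of at most quadratic growth. In particular, it solves the kinetic formulation of Lions, Perthame and Tadmor with a nonnegative measure. The result holds for all $\gamma>1$, needs neither smallness nor bounded variation, and allows vacuum in the limit. The proof replaces each extremal entropy by a weighted saddle-point functional whose dissipation has a sign for every $\ep>0$.}
\end{quote}

{\footnotesize{\it Mathematics Subject Classification}\/ (2020): Primary: 35L65, 35Q30, 76N10.}

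\section{Introduction}
We are concerned with the one-dimensional isentropic Navier--Stokes equations
\begin{equation}\label{NS}
\begin{cases}
\pa_t\rho+\pa_x(\rho u)=0,\\
\pa_t(\rho u)+\pa_x\big(\rho u^2+p(\rho)\big)=\ep\pa_x^2u,
\end{cases}
\end{equation}
where $\rho$ is the density, $u$ is the velocity and $\ep\in(0,1]$ is the viscosity. The pressure is
\[
p(\rho)=\kappa\rho^\gamma,\qquad\gamma>1,\qquad\theta=\frac{\gamma-1}2,\qquad\kappa=\frac{\theta^2}\gamma .
\]
The value of $\kappa$ is a normalization, reached by multiplying $\rho$ and $\ep$ by a constant. For $\ep=0$, \eqref{NS} is the isentropic Euler system. Its weak entropies and their fluxes are
\begin{equation}\label{pair}
\begin{split}
\eta^\psi&=\rho\int_{-1}^1\psi(u+\rho^\theta z)\chi(z)\,dz,\\
q^\psi&=\rho\int_{-1}^1(u+\theta\rho^\theta z)\psi(u+\rho^\theta z)\chi(z)\,dz,
\end{split}
\end{equation}
where $\chi(z)=c_\lambda(1-z^2)^\lambda$, $\lambda=\frac{3-\gamma}{2(\gamma-1)}$ and $\int_{-1}^1\chi=1$. The entropy $\eta^\psi$ is convex in $(\rho,\rho u)$ exactly when $\psi$ is convex (see \cite{LPT}). The admissibility condition for the Euler system is that
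\begin{equation}\label{EI}
\pa_t\eta^\psi+\pa_xq^\psi\le0
\end{equation}
for every convex $\psi$. Our goal is to derive this condition from \eqref{NS}.

Solutions of the Euler system with large data were constructed by DiPerna \cite{DiPerna}, Ding--Chen--Luo \cite{DCL}, Chen \cite{Chen86}, Lions--Perthame--Tadmor \cite{LPT} and Lions--Perthame--Souganidis \cite{LPS}; see LeFloch--Westdickenberg \cite{LW} for data of finite energy. These works use artificial viscosity or difference schemes. An artificial viscosity acting equally on $\rho$ and $\rho u$ dissipates every convex entropy, and so \eqref{EI} passes to the limit.

The physical viscosity behaves differently. A smooth solution of \eqref{NS} satisfies
\begin{equation}\label{balance}
\pa_t\eta^\psi+\pa_xq^\psi
=\ep\pa_x\Big(\pa_xu\int_{-1}^1\psi'(u+\rho^\theta z)\chi\,dz\Big)-d^\ep_\psi,
\end{equation}
where
\begin{equation}\label{diss}
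d^\ep_\psi=\ep\int_{-1}^1\psi''(u+\rho^\theta z)\,
\pa_xu\,\big(\pa_xu+z\,\pa_x\rho^\theta\big)\chi(z)\,dz .
\end{equation}
If $\psi$ is quadratic, the mixed term cancels and we obtain the energy inequality. For other convex $\psi$, the function $d^\ep_\psi$ can take both signs.

Chen--Perepelitsa \cite{CP} singled out this lack of sign as a main obstacle to the inviscid limit of \eqref{NS}. They proved compactness for large data in spite of it. Accordingly, their notion of solution \cite[Definition 2.1]{CP} requires \eqref{EI} only for $\psi\in\{\pm1,\pm\xi,\xi^2\}$, that is, for mass, momentum and energy. The method was extended to capillary fluids by Germain--LeFloch \cite{GL} and to other pressure laws by Schrecker--Schulz \cite{SS1,SS2}. The latter authors obtain a kinetic equation for the limit, with a measure whose sign is known only after integration in the kinetic variable.

More is known when the limit can be identified with a given solution. This is the case for shock layers (Gilbarg \cite{Gilbarg}, Hoff--Liu \cite{HL}) and for perturbations of a single shock (Kang--Vasseur \cite{KV}; see \cite{Strong} for shocks of arbitrary strength). For a class of density-dependent viscosities, Chen--Kang--Vasseur \cite{CKV} showed that data of small total variation lead to the small $BV$ solution. In these situations admissibility can be read off from the jumps of the limit. For general large data no such description is available, and to our knowledge it has remained open whether the limit in \cite{CP} satisfies \eqref{EI} for all convex $\psi$. We show here that it does.

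Our assumptions are local. Below, $\cO$ is an open subset of the $(t,x)$-plane and $\ep$ runs through a sequence tending to $0$.

\begin{definition}[Finite-energy sequence]\label{def:seq}
A sequence $(\rho^\ep,u^\ep)$ of $C^2$ solutions of \eqref{NS} in $\cO$ with $\rho^\ep>0$ is a finite-energy sequence if, for every compact rectangle $J\times K\subset\cO$, the quantities
\begin{equation}\label{bounds}
\begin{gathered}
\sup_{t\in J}\int_K\big(\rho^\ep|u^\ep|^2+(\rho^\ep)^\gamma\big)\,dx,\qquad
\iint_{J\times K}\big(\rho^\ep|u^\ep|^3+(\rho^\ep)^{\gamma+\theta}\big)\,dx\,dt,\\
\ep\iint_{J\times K}\big(|\pa_xu^\ep|^2+|\pa_x(\rho^\ep)^\theta|^2\big)\,dx\,dt
\end{gathered}
\end{equation}
are bounded independently of $\ep$.
\end{definition}

\begin{definition}[Entropy solution]\label{def:sol}
Let $\rho\ge0$ and $m$ be measurable in $\cO$, with $m=0$ a.e.\ on $\{\rho=0\}$. Put $u=m/\rho$ where $\rho>0$ and $u=0$ elsewhere. We call $(\rho,m)$ an entropy solution of the Euler system if $\rho|u|^3+\rho^{\gamma+\theta}\in L^1_{\rm loc}(\cO)$ and \eqref{EI} holds in the sense of distributions for every convex $\psi$ with $|\psi(\xi)|\le C(1+\xi^2)$.
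\end{definition}

The choices $\psi=\pm1,\pm\xi$ show that an entropy solution is a weak solution. Finite-energy sequences for the Cauchy problem are provided by the following known result, which we use only for Corollary \ref{cor}.

\begin{proposition}[{\cite[Lemmas 3.1, 3.2, 3.4 and Theorem 8.1]{CP}}]\label{prop:CP}
Let $\rho^\pm>0$ and $u^\pm\in\R$, and let $\bar\rho,\bar u$ be smooth monotone functions equal to $\rho^\pm,u^\pm$ for large $\pm x$. Let $(\rho_0^\ep,u_0^\ep)$ be smooth data with $\inf\rho_0^\ep>0$ such that
\[
\sup_\ep\int_\R\Big(\rho_0^\ep|u_0^\ep-\bar u|^2+\rho_0^\ep|u_0^\ep-\bar u|
+p(\rho_0^\ep|\bar\rho)+\ep^2\frac{|\pa_x\rho_0^\ep|^2}{(\rho_0^\ep)^3}\Big)\,dx<\infty,
\]
where $p(\rho|\bar\rho)=p(\rho)-p(\bar\rho)-p'(\bar\rho)(\rho-\bar\rho)$. Assume that $(\rho_0^\ep,\rho_0^\ep u_0^\ep)\to(\rho_0,m_0)$ in the sense of distributions. Then the corresponding global smooth solutions of \eqref{NS} form a finite-energy sequence in $(0,\infty)\times\R$. Along a subsequence, $(\rho^\ep,\rho^\ep u^\ep)$ converges a.e.\ to a weak solution of the Euler system which attains the data $(\rho_0,m_0)$ in the sense of distributions.
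\end{proposition}

Our main result reads as follows.

\begin{theorem}\label{main}
Let $\gamma>1$ and let $(\rho^\ep,u^\ep)$ be a finite-energy sequence in $\cO$.
\begin{itemize}
\item[\bf(i)] If $\psi\in C^2(\R)$ is convex and $\psi''$ has compact support, then
\[
\liminf_{\ep\to0}\iint\zeta\,d^\ep_\psi\,dx\,dt\ge0
\qquad\text{for every nonnegative }\zeta\in C_c(\cO).
\]
\item[\bf(ii)] If $(\rho^\ep,\rho^\ep u^\ep)\to(\rho,m)$ a.e.\ in $\cO$, then $(\rho,m)$ is an entropy solution of the Euler system.
\end{itemize}
\end{theorem}

\begin{remark}
No bound on the amplitude or the total variation is assumed, the limit may contain vacuum, and no trace property is needed. Since the statement is local, it also applies to periodic problems and to the interior of boundary value problems whenever \eqref{bounds} is available.
\end{remark}

\begin{remark}
The identity behind the proof uses the power law for the pressure and the constancy of the viscosity. We make no claim for other constitutive laws, or about uniqueness of the limit.
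\end{remark}

Combined with Proposition \ref{prop:CP}, the theorem yields the kinetic formulation of \cite{LPT} for the physical inviscid limit.

\begin{corollary}\label{cor}
Every limit obtained in Proposition \ref{prop:CP} is an entropy solution in $(0,\infty)\times\R$. Moreover, the function $X=c_\lambda\big(\rho^{2\theta}-(\xi-u)^2\big)_+^\lambda$, taken to be zero where $|\xi-u|\ge\rho^\theta$, satisfies
\begin{equation}\label{kinetic}
\pa_tX+\pa_x\big[(\theta\xi+(1-\theta)u)X\big]=-\pa_\xi^2\mathfrak m
\end{equation}
with a nonnegative measure $\mathfrak m$ on $(0,\infty)\times\R\times\R$, finite on $Q\times\R$ for every compact $Q\subset(0,\infty)\times\R$.
\end{corollary}

Let us describe the method. By superposition and Galilean invariance, the main case is $\psi(\xi)=\xi_+$. For this $\psi$ we write $\eta^\psi/\rho$ as a maximum over a kinetic variable $Z$ and a minimum over an auxiliary density $e^s$. In the mass coordinate we couple the fields $Z$ and $s$ by a gradient term of order $\ep$. The saddle value of the resulting functional is close to the entropy, and its dissipation is nonnegative because $\sinh(a\tau)/a$ increases with $a$ for $\tau>0$. To first order, the coupling moves the velocity halfway to the effective velocity of Kanel' \cite{Kanel} and Bresch--Desjardins \cite{BD}. Such intermediate velocities also appear in the $\kappa$-entropy of Bresch--Desjardins--Zatorska \cite{BDZ}. The difference here is that $s$ is determined by a boundary value problem, so that the correction is nonlocal.

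Section \ref{sec:pre} contains the properties of the weak entropies, the construction of the saddle point and the pointwise inequalities. In Section \ref{sec:proof} we prove Theorem \ref{main}, first in the mass coordinate and then in the original variables, where the vacuum needs a separate argument. Section \ref{sec:kin} deals with the kinetic formulation.

\section{Preliminaries}\label{sec:pre}
We often use $\gamma=2\theta+1$, and we write $N=1+|u|+\rho^\theta$. The first two bounds in \eqref{bounds} say that $\rho N^2$ is locally bounded in $L^\infty_tL^1_x$ and that $\rho N^3$ is locally bounded in $L^1$.

\subsection{The weak entropies}
For $Z\in[-1,1]$ set
\[
\Phi_0(Z)=\int_Z^1\chi\,dz,\qquad\Phi_1(Z)=\int_Z^1z\chi\,dz,\qquad
\Gamma(Z)=\Phi_0(Z)-Z\Phi_1(Z).
\]
Since $2(\lambda+1)=(\theta+1)/\theta$, we have on $(-1,1)$
\begin{equation}\label{Phi}
\Phi_1=\frac\theta{\theta+1}(1-Z^2)\chi,\qquad
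\Phi_1'=Z\Phi_0',\qquad\Gamma'=-\frac\gamma\theta\Phi_1 .
\end{equation}
All three functions take values in $[0,1]$. Moreover $\Phi_1$ is even, $\Phi_1(\pm1)=0$, $\Gamma(1)=0$ and $\Gamma(-1)=1$. We write the pair \eqref{pair} as $\eta^\psi=\rho\sigma^\psi$, $q^\psi=\rho u\sigma^\psi+f^\psi$, where
\[
\sigma^\psi=\int_{-1}^1\psi(u+\rho^\theta z)\chi\,dz,\qquad
f^\psi=\theta\rho^{\theta+1}\int_{-1}^1z\psi(u+\rho^\theta z)\chi\,dz,
\]
and we put $D_t=\pa_t+u\pa_x$.

\begin{lemma}\label{lem:ent}
\begin{itemize}
\item[\bf(i)] For locally Lipschitz $\psi$,
\[
f^\psi=\theta\rho^\gamma\int_{-1}^1\psi'(u+\rho^\theta z)\Phi_1(z)\,dz .
\]
In particular $|f^\psi|\le\|\psi'\|_\infty\,p(\rho)$, and $(\sigma^\psi,f^\psi)=(u,p(\rho))$ for $\psi(\xi)=\xi$.
\item[\bf(ii)] Let $\psi(\xi)=\xi_+$ and $\rho>0$, and let $Z_*(\rho,u)$ be the point of $[-1,1]$ closest to $-u/\rho^\theta$. Then $f^\psi=\Gamma(Z_*)p(\rho)$, and
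\[
\Delta(\rho,u,Z):=\sigma^\psi-\Phi_0(Z)u-\Phi_1(Z)\rho^\theta\ge0,
\]
with equality if and only if $Z=Z_*$.
\item[\bf(iii)] If $(\rho,u)$ is a $C^2$ solution of \eqref{NS} with $\rho>0$, $\psi\in C^2$ and $\zeta\in C^1_c$, then
\begin{equation}\label{weak}
\iint\zeta\,d^\ep_\psi
=\iint\Big(\rho\sigma^\psi D_t\zeta+\big(f^\psi-\ep\,\pa_u\sigma^\psi\,\pa_xu\big)\pa_x\zeta\Big).
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
We integrate by parts using $z\chi=-\Phi_1'$. Together with $\theta\rho^\gamma\int_Z^1\Phi_1=\Gamma(Z)p(\rho)$, this gives (i) and the formula for $f^\psi$ in (ii). The rest of (ii) follows from $\Phi_0(Z)u+\Phi_1(Z)\rho^\theta=\int_Z^1(u+\rho^\theta z)\chi\,dz$.

For (iii), we have $\pa_uf^\psi=\rho^2\pa_\rho\sigma^\psi$ and, by \eqref{Phi},
\[
\pa_\rho f^\psi=\rho^{2\theta}\int_{-1}^1\psi'(u+\rho^\theta z)\big(\theta(\theta+1)\Phi_1+\theta^2z^2\chi\big)\,dz
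=p'(\rho)\,\pa_u\sigma^\psi .
\]
Hence $\rho D_t\sigma^\psi+\pa_xf^\psi=\ep\,\pa_u\sigma^\psi\,\pa_x^2u$. This is \eqref{balance}, and \eqref{weak} is its weak form.
\end{proof}

\subsection{A weighted saddle-point functional}
For $\rho>0$ and $s\in\R$ we use throughout the notation $R=e^s$ and $\tau=s-\log\rho$. Define
\[
g(\rho,s)=\frac\theta\gamma\frac{R^{\theta+1}}\rho+\frac{\theta+1}\gamma\frac{\rho^{2\theta}}{R^\theta}
=\rho^\theta\Big(\frac\theta\gamma e^{(\theta+1)\tau}+\frac{\theta+1}\gamma e^{-\theta\tau}\Big).
\]
This function is convex in $s$. For some $c=c(\gamma)>0$,
\begin{equation}\label{gmin}
g(\rho,\log\rho)=\rho^\theta,\qquad g(\rho,s)\ge\rho^\theta(1+c\tau^2).
\end{equation}
Differentiation gives
\begin{equation}\label{gid}
\begin{gathered}
\pa_sg=\frac{\theta(\theta+1)}\gamma\,\frac{R^\gamma-\rho^\gamma}{\rho R^\theta},\qquad
\rho^2\pa_\rho g+2\rho\,\pa_sg=\theta R^{\theta+1},\\
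(\theta+1)g-\pa_sg=(\theta+1)\rho^{2\theta}R^{-\theta}.
\end{gathered}
\end{equation}

Fix $\ep>0$, an interval $[y_1,y_2]$ and a positive weight $w\in C^1([y_1,y_2])$. Let $\rho>0$ and $u$ be continuous on $[y_1,y_2]$. We call $Z\in C^1([y_1,y_2])$ admissible if either $|Z|<1$ everywhere or $Z\equiv\pm1$. For admissible $Z$ and Lipschitz $s$, put
\begin{equation}\label{F}
F(Z,s)=\int_{y_1}^{y_2}w\Big(\Phi_0(Z)u+\Phi_1(Z)g(\rho,s)-\frac\ep2\,s\,\pa_y\Phi_0(Z)\Big)\,dy .
\end{equation}
The saddle point of $F$ will be the solution of
\begin{equation}\label{BVP}
\begin{cases}
\dfrac\ep2\pa_yZ=-\dfrac\theta{\theta+1}(1-Z^2)\,\pa_sg(\rho,s),\\[8pt]
\dfrac\ep2\pa_y(ws)=-w\big(u+Zg(\rho,s)\big),\\[8pt]
s(y_1)=0,\qquad Z(y_2)s(y_2)=|s(y_2)|,\qquad|Z|\le1 .
\end{cases}
\end{equation}
Any such $Z$ is admissible, and by \eqref{Phi}
\begin{equation}\label{EL}
\frac\ep2\pa_y\Phi_0(Z)=\Phi_1(Z)\,\pa_sg(\rho,s).
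\end{equation}

\begin{lemma}\label{lem:saddle}
Problem \eqref{BVP} has a unique $C^1$ solution $(Z,s)$. It depends continuously on $(\rho,u)$ in the uniform norm, and
\begin{equation}\label{saddle}
F(\tilde Z,s)\le F(Z,s)\le F(Z,\tilde s)
\end{equation}
for every admissible $\tilde Z$ and every Lipschitz $\tilde s$.
\end{lemma}
\begin{proof}
{\bf(Existence)} We use shooting, with $s(y_1)=0$ and $Z(y_1)=Z_0\in[-1,1]$. The second equation reads $\frac\ep2\pa_ys=-Zg+r$, where $r=-u-\frac\ep2s\,\pa_yw/w$. Since $g$ grows exponentially as $s\to\pm\infty$, there are $s_0,C_0>0$ such that
\[
|r|<\tfrac12g,\qquad g\le C_0\,({\rm sgn}\,s)\,\pa_sg\qquad\text{for }|s|\ge s_0 .
\]
Let $U_\pm=\{(Z,s)\;;\;\pm s>s_0,\ \pm Z<-\frac12\}$. In $U_\pm$ the function $\pm s$ increases and $\pm Z$ does not increase. So a trajectory which enters $U_\pm$ stays there as long as it exists.

We claim that a trajectory satisfies $|s|\le s_0+C_1$ until it enters $U_+\cup U_-$, where $C_1$ depends only on $C_0$ and $\theta$. Suppose that $s(y'')>s_0$ and that the trajectory has not entered $U_+$ up to $y''$. Let $y'<y''$ be the last point with $s(y')=s_0$. Then $\pa_ys(y')\ge0$, which forces $Z(y')<\frac12$. On $[y',y'']$ the function $Z$ is nonincreasing and at least $-\frac12$. Thus $|Z|\le\frac12$ there, and
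\[
\frac\ep2\pa_ys\le g\le C_0\pa_sg\le-\frac{4(\theta+1)}{3\theta}C_0\cdot\frac\ep2\pa_yZ .
\]
Integration gives the upper bound. The lower bound is symmetric.

Let $A_\pm$ be the set of those $Z_0$ whose trajectory either enters $U_\pm$, or exists up to $y_2$ with $\pm s(y_2)>0$. These sets are disjoint and relatively open in $[-1,1]$. If some $Z_0$ belongs to neither, its trajectory exists up to $y_2$ by the claim and has $s(y_2)=0$, so it solves \eqref{BVP}. Otherwise one of the two sets is all of $[-1,1]$. If it is $A_+$, take $Z_0=1$. Then $Z\equiv1$ never enters $U_+$, so the trajectory exists up to $y_2$ with $s(y_2)>0$, and again it solves \eqref{BVP}. If it is $A_-$, take $Z_0=-1$.

{\bf(Saddle property)} Let $(Z,s)$ be any solution. Integrating by parts and using the second equation, we get
\[
F(\tilde Z,s)=\int_{y_1}^{y_2}wg(\rho,s)\int_{\tilde Z}^1(z-Z)\chi(z)\,dz\,dy
-\frac\ep2w(y_2)s(y_2)\Phi_0(\tilde Z(y_2)).
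\]
The first term is maximal precisely for $\tilde Z=Z$. The second is also maximal for $\tilde Z=Z$, by the condition at $y_2$. This proves the first inequality in \eqref{saddle}, with equality only if $\tilde Z=Z$. The second inequality follows from \eqref{EL} and the convexity of $g$ in $s$.

{\bf(Uniqueness and continuity)} Two solutions satisfy
\[
F(Z^2,s^1)\le F(Z^1,s^1)\le F(Z^1,s^2)\le F(Z^2,s^2)\le F(Z^2,s^1).
\]
Hence $Z^1=Z^2$, and then $s^1=s^2$ by the second equation. The condition at $y_2$ prevents a solution from entering $U_\pm$. Therefore $|s|\le s_0+C_1$, with constants that are locally uniform in $(\rho,u)$. Continuity follows from the Arzel\`a--Ascoli theorem and uniqueness.
\end{proof}

\subsection{Pointwise inequalities}
For $\rho>0$, $u,s\in\R$ and $Z\in[-1,1]$, we define
\begin{align}
b&=\theta\,\Phi_1(Z)R^{\theta+1},\qquad\omega=u+ZR^\theta,\nonumber\\
\cD&=2\Phi_1(Z)\,\pa_sg\,\big(p(R)-p(\rho)\big)+(\gamma+1)\,b\,\omega\,\big(u+Z\rho^{2\theta}R^{-\theta}\big),\label{D}\\
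\cR&=Z\Phi_1(Z)\big(p(\rho)-p(R)\big)+\big(1-(\theta+1)s\big)b\,\omega .\label{R}
\end{align}
Here $\cD$ will be the dissipation and $\cR$ the error in the flux. The next lemma is the source of the sign in Theorem \ref{main}.

\begin{lemma}\label{lem:point}
We have $\cD\ge0$. For every $\delta>0$ there is $C_\delta=C(\gamma,\delta)$ such that
\[
|\cR|\le\delta\,(1+\rho^{\gamma+\theta})+C_\delta\cD .
\]
\end{lemma}
\begin{proof}
Put $\omega_0=u+Z\rho^\theta\cosh\theta\tau$. Then
\[
\omega=\omega_0+Z\rho^\theta\sinh\theta\tau,\qquad
u+Z\rho^{2\theta}R^{-\theta}=\omega_0-Z\rho^\theta\sinh\theta\tau .
\]
Also $(R^\gamma-\rho^\gamma)^2/(\rho R^\gamma)=4\rho^{2\theta}\sinh^2(\gamma\tau/2)$. By \eqref{gid} we therefore have
\[
\cD=(\gamma+1)\,b\,\Big\{\omega_0^2+\rho^{2\theta}\Big(\frac{4\theta^2}{\gamma^2}\sinh^2\frac{\gamma\tau}2-Z^2\sinh^2\theta\tau\Big)\Big\}.
\]
Let $\tau_1=\min\{|\tau|,1\}$ and $L=\max\{\rho,R\}$. Since $2\theta<\gamma$,
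\[
\frac{4\theta^2}{\gamma^2}\sinh^2\frac{\gamma\tau}2-\sinh^2\theta\tau
=2\theta^2\sum_{n\ge2}\frac{\gamma^{2n-2}-(2\theta)^{2n-2}}{(2n)!}\,\tau^{2n}
\ge c\,\tau_1^4\,e^{\gamma|\tau|}.
\]
Moreover $R^{\theta+1}\rho^{2\theta}e^{\gamma|\tau|}\ge L^{\gamma+\theta}$. Using $Z^2\le1$, we conclude that
\begin{equation}\label{Dlow}
\cD\ge b\,\omega_0^2+c\,\Phi_1\tau_1^4L^{\gamma+\theta}\ge0 .
\end{equation}

To estimate $\cR$, note that $b\rho^\theta\sinh\theta\tau=\frac\theta2\Phi_1R(R^{2\theta}-\rho^{2\theta})$. We also have $(1+|s|)R\le C(1+L^{1+\theta})$ and $|R^a-\rho^a|\le C\tau_1L^a$ for $a=2\theta$ and $a=\gamma$. Hence
\[
|\cR|\le CT+C(1+|s|)\,b\,|\omega_0|,\qquad T=\Phi_1\tau_1L^{2\theta}(1+L^{1+\theta}).
\]
Let $0<\delta<1$. If $\tau_1\le\delta$, then $L\le e\rho$ and $T\le C\delta(1+\rho^{\gamma+\theta})$. If $L^{2\theta}\le\delta$, then $T\le2\delta$. In the remaining case $T\le C_\delta\cD$ by \eqref{Dlow}. For the other term, \eqref{Dlow} gives
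\[
(1+|s|)b|\omega_0|\le\delta(1+|s|)^2b+\delta^{-1}\cD .
\]
Distinguishing $\tau\le1$ from $\tau>1$, we also obtain
\[
(1+|s|)^2b\le C\Phi_1(1+R^{\gamma+\theta})\le C(1+\rho^{\gamma+\theta}+\cD).
\]
Replacing $\delta$ by $\delta/C$ completes the proof.
\end{proof}

\section{Proof of main theorem (Theorem \ref{main})}\label{sec:proof}
We omit the superscript $\ep$ on solutions when no confusion can arise. Constants do not depend on $\ep$.

We first work in the mass coordinate $y$, in which $dy=\rho\,dx$ at fixed time and $D_t$ becomes $\pa_t$. The system \eqref{NS} takes the form
\begin{equation}\label{Lag}
\pa_t\rho=-\rho^2\pa_yu,\qquad\pa_tu=-\pa_yP,\qquad P=p(\rho)-\ep\rho\,\pa_yu .
\end{equation}
Let $(\rho,u)$ be a $C^2$ solution of \eqref{Lag} on $J\times[y_1,y_2]$ with $\rho>0$, and let the weight $w$ be independent of $t$. Denote by $F_t$ the functional \eqref{F} formed with $(\rho(t),u(t))$, and by $(Z(t),s(t))$ the solution of \eqref{BVP}. Define
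\[
\cE(t)=F_t\big(Z(t),s(t)\big).
\]

\begin{lemma}\label{lem:deriv}
The function $\cE$ is of class $C^1$, and
\begin{equation}\label{dE}
\begin{split}
\frac{d\cE}{dt}+\frac1\ep\int_{y_1}^{y_2}w\,\cD\,dy
&=\int_{y_1}^{y_2}\pa_yw\,\Big(\Gamma(Z)p(\rho)-\ep\Phi_0(Z)\rho\,\pa_yu+\cR\Big)\,dy\\
&\quad-\Big[wH\Big]_{y_1}^{y_2},
\end{split}
\end{equation}
where $H=\Phi_0(Z)P+b\,\omega-Z\Phi_1(Z)p(R)$. At $y_1$ and $y_2$ we have $|H|\le C(1+|u|+|P|)$.
\end{lemma}
\begin{proof}
By \eqref{saddle},
\[
(F_{t'}-F_t)\big(Z(t),s(t')\big)\le\cE(t')-\cE(t)\le(F_{t'}-F_t)\big(Z(t'),s(t)\big).
\]
The last term of \eqref{F} cancels in $F_{t'}-F_t$, and $(Z,s)$ is continuous in $t$ by Lemma \ref{lem:saddle}. Thus $\cE$ is of class $C^1$ and
\[
\frac{d\cE}{dt}=\int_{y_1}^{y_2}wS\,dy,\qquad S=\Phi_0\,\pa_tu+\Phi_1\,\pa_\rho g\,\pa_t\rho,
\]
where $\Phi_j$ stands for $\Phi_j(Z)$. From \eqref{Lag}, \eqref{EL} and \eqref{gid},
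\begin{align*}
S&=-\pa_y(\Phi_0P)+p(\rho)\pa_y\Phi_0-\Phi_1\big(2\rho\,\pa_sg+\rho^2\pa_\rho g\big)\pa_yu\\
&=-\pa_y(\Phi_0P)+p(\rho)\pa_y\Phi_0-b\,\pa_yu .
\end{align*}
Since $Z\Phi_1=\Phi_0-\Gamma$, \eqref{Phi} and $\gamma\kappa=\theta^2$ give
\[
\pa_y\big(Z\Phi_1p(R)\big)=p(R)\pa_y\Phi_0+b\,\pa_y(ZR^\theta).
\]
Substituting $u=\omega-ZR^\theta$, we obtain
\begin{equation}\label{S}
S=-\pa_yH+\big(p(\rho)-p(R)\big)\pa_y\Phi_0+\omega\,\pa_yb .
\end{equation}
Next, $\pa_y\Phi_1=Z\pa_y\Phi_0$. So \eqref{EL}, the second equation of \eqref{BVP} and \eqref{gid} imply
\begin{align*}
\frac\ep2\pa_yb&=b\Big(Z\pa_sg+(\theta+1)\frac\ep2\pa_ys\Big)\\
&=-(\theta+1)\,b\,\Big(u+Z\rho^{2\theta}R^{-\theta}+\frac\ep2\,s\,\frac{\pa_yw}w\Big).
\end{align*}
We insert this and \eqref{EL} into \eqref{S}. In view of \eqref{D} and $2(\theta+1)=\gamma+1$, the result is
\[
S=-\pa_yH-\frac1\ep\cD-(\theta+1)s\,b\,\omega\,\frac{\pa_yw}w .
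\]
Multiplying by $w$, integrating by parts and using \eqref{R}, we arrive at \eqref{dE}. Finally, at each end point either $s=0$ or $\Phi_1=0$. This gives the bound on $H$.
\end{proof}

Now consider a sequence of $C^2$ solutions of \eqref{Lag} with $\rho>0$ on a fixed compact rectangle $J\times I$, such that
\begin{equation}\label{Lbound}
\iint_{J\times I}\Big(\frac1\rho+|u|^3+\rho^{\gamma+\theta}
+\ep\rho\big(|\pa_yu|^2+|\pa_y\rho^\theta|^2\big)\Big)\,dy\,dt\le C .
\end{equation}
Note that then
\begin{equation}\label{visc}
\ep\iint_{J\times I}\rho\,|\pa_yu|\,dy\,dt\le C\sqrt\ep .
\end{equation}
We fix a positive weight $w\in C^1(I)$ and define $\cE$, $Z$, $s$ on a subinterval $I_\ep=[y_1,y_2]$ of $I$, which may depend on $\ep$. The following lemma compares $\cE$ with the entropy.

\begin{lemma}\label{lem:comp}
Assume \eqref{Lbound} and let $\psi(\xi)=\xi_+$. Then, as $\ep\to0$,
\[
\int_J\Big|\cE(t)-\int_{I_\ep}w\,\sigma^\psi\,dy\Big|\,dt\to0,\qquad
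\iint_{J\times I_\ep}\big|\Gamma(Z)p(\rho)-f^\psi\big|\,dy\,dt\to0 .
\]
\end{lemma}
\begin{proof}
Put $E(t)=\int_{I_\ep}w\sigma^\psi\,dy$. For $0<\delta<1$ let $B_\delta=[\delta,\delta^{-1}]\times[-\delta^{-1},\delta^{-1}]$. By \eqref{Lbound}, the set where $(\rho,u)\notin B_\delta$ has measure at most $C\delta$, and $N$ is bounded in $L^3(J\times I)$.

For an upper bound on $\cE$, we take $\tilde s=\log\max\{\rho,\delta\}$ in \eqref{saddle}. We have
\[
g(\rho,\tilde s)\le\rho^\theta+\delta^\theta(1+\rho^{-1}),\qquad
|\tilde s|+|\pa_y\tilde s|\le C_\delta\big(1+\rho+\rho^{1/2}|\pa_y\rho^\theta|\big).
\]
After an integration by parts, the last term of $F_t(Z,\tilde s)$ is bounded by $C\ep\|\tilde s(t)\|_{W^{1,1}(I)}$. Hence
\begin{equation}\label{upper}
\cE\le E-\int_{I_\ep}w\,\Delta(\rho,u,Z)\,dy+r_1,\qquad
\int_J|r_1|\,dt\le C\delta^\theta+C_\delta\sqrt\ep .
\end{equation}

For a lower bound, choose $\tilde Z\in C_c^\infty((0,\infty)\times\R)$ with $\max|\tilde Z|<1$ and $\Delta(\rho,u,\tilde Z(\rho,u))\le\delta$ on $B_\delta$. This is possible because $Z_*$ is continuous. We use $\tilde Z(\rho,u)$ in \eqref{saddle}. The function $Y=\frac\ep2\pa_y\Phi_0(\tilde Z(\rho,u))$ vanishes unless $\rho$ lies in a compact subset of $(0,\infty)$ depending on $\delta$. So $\iint Y^2\le C_\delta\ep$ by \eqref{Lbound}. Writing $s=\tau+\log\rho$ and using \eqref{gmin}, we get
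\[
\Phi_1(\tilde Z)g(\rho,s)-sY\ge\Phi_1(\tilde Z)\rho^\theta-C_\delta(|Y|+Y^2).
\]
Outside $B_\delta$ we use $\Delta\le CN$ and H\"older's inequality. This yields
\begin{equation}\label{lower}
\cE\ge E-r_2,\qquad\int_J|r_2|\,dt\le C\delta^{2/3}+C_\delta\sqrt\ep .
\end{equation}

Since $\Delta\ge0$ and $\delta$ is arbitrary, \eqref{upper} and \eqref{lower} give the first assertion. They also give $\iint_{J\times I_\ep}\Delta(\rho,u,Z)\to0$. By Lemma \ref{lem:ent} (ii) and compactness,
\[
|\Gamma(Z)p(\rho)-f^\psi|\le\delta+C_\delta\,\Delta(\rho,u,Z)\qquad\text{on }B_\delta\times[-1,1].
\]
Outside $B_\delta$ the left-hand side is at most $p(\rho)$, whose integral over that set is at most $C\delta^{\theta/(\gamma+\theta)}$. The second assertion follows.
\end{proof}

The two lemmas give the entropy inequality in the mass coordinate.

\begin{proposition}\label{prop:Lag}
Assume \eqref{Lbound}, and let $\psi$ be as in Theorem \ref{main} (i). Let $\alpha,\beta\ge0$ be $C^1$ functions with compact support in the interiors of $J$ and $I$, respectively. Then
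\begin{equation}\label{LagEI}
\liminf_{\ep\to0}\iint_{J\times I}\big(\alpha'(t)\beta(y)\sigma^\psi+\alpha(t)\beta'(y)f^\psi\big)\,dy\,dt\ge0 .
\end{equation}
\end{proposition}
\begin{proof}
We first prove \eqref{LagEI} for $\psi(\xi)=\xi_+$. By \eqref{Lbound} and \eqref{visc}, $u$ and $P$ are bounded in $L^1(J\times I)$. By Fubini's theorem we can choose $y_1,y_2\in I$, depending on $\ep$, such that ${\rm supp}\,\beta\subset(y_1,y_2)$ and
\[
\int_J\big(|u|+|P|\big)(t,y_i)\,dt\le C,\qquad i=1,2 .
\]
Fix $\nu,\delta\in(0,1)$ and take $w=\beta+\nu$. For small $\ep$ we have $\ep C_\delta|\beta'|\le w$, with $C_\delta$ from Lemma \ref{lem:point}. The dissipation in \eqref{dE} then absorbs the term $C_\delta\cD$ in the bound for $\cR$. We multiply \eqref{dE} by $\alpha$ and integrate in time. Using \eqref{Lbound}, \eqref{visc} and $w(y_i)=\nu$, we find
\[
-\int_J\alpha'\cE\,dt\le\iint_{J\times I_\ep}\alpha\beta'\,\Gamma(Z)p(\rho)\,dy\,dt+C\big(\sqrt\ep+\delta+\nu\big),
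\]
where $C$ does not depend on $\delta$ or $\nu$. By Lemma \ref{lem:comp}, the left-hand side of \eqref{LagEI} is at least $-C(\delta+\nu)$. We let $\delta,\nu\to0$.

The system \eqref{Lag} and the condition \eqref{Lbound} are invariant under $u\mapsto u-k$. So \eqref{LagEI} also holds for $\psi(\xi)=(\xi-k)_+$, and the integrals are bounded uniformly in $\ep$ and locally uniformly in $k$. For affine $\psi$, the integral in \eqref{LagEI} tends to $0$ by \eqref{Lag} and \eqref{visc}. A general $\psi$ is the sum of an affine function and $\int\psi''(k)(\xi-k)_+\,dk$. Fatou's lemma finishes the proof.
\end{proof}

We return to the variables $(t,x)$. Let $(\rho^\ep,u^\ep)$ be a finite-energy sequence, and let $\Omega=J_0\times K$, $K=(x_-,x_+)$, be an open rectangle with compact closure in $\cO$. Define the mass coordinate $M^\ep$ on $\overline\Omega$ by
\[
\pa_xM^\ep=\rho^\ep,\qquad\pa_tM^\ep=-\rho^\ep u^\ep,
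\]
with $M^\ep=0$ at the center of $\Omega$. By \eqref{bounds},
\[
|M^\ep(t,x)-M^\ep(t,x')|\le C|x-x'|^{1-1/\gamma},\qquad
\|M^\ep(t)-M^\ep(t')\|_{L^1(K)}\le C|t-t'| .
\]
Hence $M^\ep$ is equicontinuous. Fix $\psi$ as in Theorem \ref{main} (i). By \eqref{diss} and \eqref{bounds}, $d^\ep_\psi$ is bounded in $L^1(\Omega)$. Passing to a subsequence, we may assume that
\begin{equation}\label{sub}
M^\ep\to M\ \text{ uniformly},\qquad d^\ep_\psi\rightharpoonup\mu\ \text{ weakly-$*$},
\end{equation}
where $\mu$ is a finite signed measure on $\Omega$. The limit $M$ is continuous and nondecreasing in $x$. We have to show that $\mu\ge0$.

To apply Proposition \ref{prop:Lag} we need more integrability of the density. The next lemma combines the two multipliers of \cite[Lemmas 3.3 and 3.4]{CP}, the second of which goes back to \cite{LPT}.

\begin{lemma}\label{lem:high}
\begin{itemize}
\item[\bf(i)] $\ep\iint_\Omega\rho^2N^2\,dx\,dt\to0$ as $\ep\to0$.
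\item[\bf(ii)] Let $J'\subset J_0$ be an open interval on which $\int_K\rho\,dx\ge c>0$ uniformly in $\ep$. Then $\rho^{\gamma+\theta+1}$ is bounded in $L^1_{\rm loc}(J'\times K)$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $|\pa_x\rho^{\gamma/2}|=C\rho^{1/2}|\pa_x\rho^\theta|$, we have
\[
\|\rho(t)\|_{L^\infty(K)}^\gamma\le C\big(1+\|\pa_x\rho^\theta(t)\|_{L^2(K)}^2\big).
\]
Thus $\ep\int_{J_0}\|\rho(t)\|_{L^\infty(K)}\,dt\le C\ep^{1-1/\gamma}$. Together with $\int_K\rho N^2\,dx\le C$, this proves (i).

For $t\in J'$ we have $\|u\|_{L^\infty(K)}\le c^{-1}\int_K\rho|u|\,dx+\|\pa_xu\|_{L^1(K)}$. It follows that $\ep\iint_{J'\times K}N^2\le C$. Let $\psi_1(\xi)=\int_0^\xi\sqrt{1+k^2}\,dk$. Since $|\psi_1''|\le1$, the dissipation $d^\ep_{\psi_1}$ is bounded in $L^1(\Omega)$. By Lemma \ref{lem:ent} (i) and the evenness of $\Phi_1$,
\[
|\sigma^{\psi_1}|\le CN^2,\qquad|\pa_u\sigma^{\psi_1}|\le CN,\qquad
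c'\rho^{\gamma+\theta}\le f^{\psi_1}\le C\rho N^3
\]
with $c'>0$. We apply \eqref{weak} to $\psi_1$ with the test function $\zeta M^\ep$, where $0\le\zeta\in C^1_c(J'\times K)$. As $D_tM^\ep=0$, $\pa_xM^\ep=\rho$ and $M^\ep$ is bounded,
\[
\iint\zeta\rho f^{\psi_1}\le C\iint_{J'\times K}\Big(|d^\ep_{\psi_1}|+\rho N^3+\ep|\pa_xu|(1+\rho)N\Big)\le C .
\]
This proves (ii).
\end{proof}

The mass coordinate collapses each interval of vacuum to a point. We therefore check separately that no entropy is produced in such intervals, including at their end points. For $x_*\in K$ put
\[
V_\pm(x_*)=\{(t,x)\in\Omega\;;\;\pm(x-x_*)>0,\ M(t,x)=M(t,x_*)\}.
\]

\begin{lemma}\label{lem:vac}
The restriction of $\mu$ to $V_\pm(x_*)$ vanishes.
\end{lemma}
\begin{proof}
By reflection it suffices to treat $V_-(x_*)$. For $x<x_*$ define
\begin{align*}
W^\ep(t,x)&=\int_x^{x_*}(x_*-x')^2\rho(t,x')\,dx'\\
&=2\int_x^{x_*}(x_*-x')\big(M^\ep(t,x')-M^\ep(t,x)\big)\,dx'.
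\end{align*}
Then $W^\ep$ converges uniformly to a function $W\ge0$ whose zero set is $V_-(x_*)$. The continuity equation gives
\[
\pa_xW^\ep=-(x_*-x)^2\rho,\qquad D_tW^\ep=-2\int_x^{x_*}(x_*-x')\rho u\,dx' .
\]
By the Schwarz inequality, $|D_tW^\ep|\le C\sqrt{W^\ep}$.

Let $0\le\zeta\in C^1_c(\Omega\cap\{x<x_*\})$. Let $h\in C^1([0,\infty))$ be nonincreasing, with $h(0)=1$ and $h=0$ on $[1,\infty)$. For $0<\delta<1$ set $A=\{W^\ep\le\delta\}\cap{\rm supp}\,\zeta$. Since $x_*-x$ is bounded below on ${\rm supp}\,\zeta$, each time section of $A$ carries mass at most $C\delta$. H\"older's inequality for the measure $\rho\,dx\,dt$ then shows that
\[
\iint_A\rho N\le C\delta^{2/3},\qquad\iint_A\rho N^2\le C\delta^{1/3}.
\]
We use \eqref{weak} with the test function $\zeta h(W^\ep/\delta)$, and recall that $|\sigma^\psi|\le CN$, $|\pa_u\sigma^\psi|\le C$ and $|f^\psi|\le Cp(\rho)\le C\rho N^2$. The viscous term tends to $0$ with $\ep$, by \eqref{bounds} and Lemma \ref{lem:high} (i). The other terms containing a derivative of $\zeta$ are bounded by $C\iint_A\rho N^2$. The term containing $D_tW^\ep$ is bounded by $C\delta^{-1/2}\iint_A\rho N$. Hence
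\begin{equation}\label{vac}
\begin{split}
\limsup_{\ep\to0}\bigg|&\iint\zeta h\Big(\frac{W^\ep}\delta\Big)d^\ep_\psi\\
&-\frac1\delta\iint\zeta\,\Big|h'\Big(\frac{W^\ep}\delta\Big)\Big|\,(x_*-x)^2\rho f^\psi\bigg|\le C\delta^{1/6}.
\end{split}
\end{equation}
The same estimate holds for the function $\xi$ in place of $\psi$. In that case the dissipation is zero and the flux is $p(\rho)$. So the second term in \eqref{vac}, with $f^\psi$ replaced by $p(\rho)$, has upper limit at most $C\delta^{1/6}$. Since $|f^\psi|\le Cp(\rho)$, we conclude from \eqref{vac} and \eqref{sub} that
\[
\Big|\int\zeta\,h(W/\delta)\,d\mu\Big|\le C\delta^{1/6}.
\]
Letting $\delta\to0$ gives $\int_{V_-(x_*)}\zeta\,d\mu=0$, and $\zeta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf(Assertion (i))} By a partition of unity and the choice of a subsequence realizing the lower limit, it suffices to show that every measure $\mu$ arising in \eqref{sub} is nonnegative. Put
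\[
\Theta(t,x)=(t,M(t,x)),\qquad
G=\{(t,y)\;;\;t\in J_0,\ M(t,x_-)<y<M(t,x_+)\}.
\]
The set $G$ is open. We claim that the image measure $\Theta_\#\mu$ is nonnegative on $G$.

Each point of $G$ lies in the interior of a compact rectangle $J\times I\subset G$ with the following property. There are an open interval $J'$ with $J\subset J'\subset J_0$ and a compact interval $K'\subset K$ such that $I\subset M^\ep(t,K')$ for all $t\in J'$ and all small $\ep$. In particular $\int_K\rho\,dx\ge|I|$ on $J'$, so Lemma \ref{lem:high} (ii) applies.

In the variables $(t,y)=(t,M^\ep(t,x))$ our solutions satisfy \eqref{Lag} on $J\times I$. Since $dy=\rho\,dx$ and $\pa_y=\rho^{-1}\pa_x$, the integral in \eqref{Lbound} is at most
\[
\iint_{J\times K'}\Big(1+\rho|u|^3+\rho^{\gamma+\theta+1}+\ep|\pa_xu|^2+\ep|\pa_x\rho^\theta|^2\Big)\,dx\,dt\le C .
\]
Let $\alpha,\beta$ be as in Proposition \ref{prop:Lag}. The function $\alpha(t)\beta(M^\ep)$ is supported in $J\times K'$, and \eqref{weak} gives
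\begin{align*}
\iint\alpha\,\beta(M^\ep)\,d^\ep_\psi\,dx\,dt
&=\iint_{J\times I}\big(\alpha'\beta\sigma^\psi+\alpha\beta'f^\psi\big)\,dy\,dt\\
&\quad-\ep\iint\alpha\,\beta'(M^\ep)\,\rho\,\pa_u\sigma^\psi\,\pa_xu\,dx\,dt .
\end{align*}
The last term tends to $0$ by \eqref{bounds} and Lemma \ref{lem:high} (i). So \eqref{sub} and Proposition \ref{prop:Lag} imply $\int\alpha(t)\beta(M(t,x))\,d\mu\ge0$. Taking translates of a product mollifier for $\alpha(t)\beta(y)$, we see that $\Theta_\#\mu\ge0$ in the interior of $J\times I$. The claim follows.

Let $V$ be the union of the sets $V_\pm(x_*)$ over all rational $x_*\in K$. By Lemma \ref{lem:vac}, $|\mu|(V)=0$. If $(t,x)\in\Omega\setminus V$, then
\[
M(t,x')<M(t,x)<M(t,x'')\qquad\text{whenever }x_-\le x'<x<x''\le x_+ .
\]
Thus every compact set $Q\subset\Omega\setminus V$ satisfies $\Theta(Q)\subset G$ and $\Theta^{-1}(\Theta(Q))=Q$. It follows that $\mu(Q)=\Theta_\#\mu(\Theta(Q))\ge0$. By inner regularity, $\mu\ge0$.

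{\bf(Assertion (ii))} Fatou's lemma gives $\rho|u|^3+\rho^{\gamma+\theta}\in L^1_{\rm loc}(\cO)$, and Vitali's theorem gives $\rho^\ep\to\rho$ in $L^1(\Omega)$. For measurable $A\subset\Omega$, H\"older's inequality yields
\[
\iint_A\rho^\ep(N^\ep)^2\le C\Big(\iint_A\rho^\ep\Big)^{1/3}.
\]
So $\rho^\ep(N^\ep)^2$ is uniformly integrable, and it tends to $0$ in $L^1(\Omega\cap\{\rho=0\})$. In particular $m=0$ a.e.\ on $\{\rho=0\}$.

First let $\psi$ be as in (i). Then $|\eta^\psi|+|q^\psi|\le C\rho N^2$, and $u^\ep\to u$ a.e.\ on $\{\rho>0\}$. Hence $\eta^\psi$ and $q^\psi$ converge in $L^1_{\rm loc}(\cO)$ to their values at $(\rho,u)$. The first term on the right-hand side of \eqref{balance} tends to $0$ in the sense of distributions. Therefore \eqref{EI} follows from (i).

Finally, let $\psi$ be convex with $|\psi(\xi)|\le C(1+\xi^2)$. We continue it affinely outside $[-n,n]$ by supporting lines and mollify at scale $1/n$. This gives functions $\psi_n$ as in (i) which converge locally uniformly to $\psi$ and satisfy $|\psi_n(\xi)|\le C'(1+\xi^2)$. Since $|\eta^{\psi_n}|+|q^{\psi_n}|\le C\rho N^3\in L^1_{\rm loc}(\cO)$, dominated convergence gives \eqref{EI} for $\psi$.
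\end{proof}

\section{Remark on the kinetic formulation}\label{sec:kin}
The passage from the entropy inequalities to the kinetic equation is the one of \cite{LPT}. We include it because our solutions need not be bounded.

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion follows from Proposition \ref{prop:CP} and Theorem \ref{main} (ii). Since $2\theta\lambda+\theta=1$, the substitution $\xi=u+\rho^\theta z$ in \eqref{pair} gives
\[
\eta^\psi=\int_\R\psi(\xi)X\,d\xi,\qquad
q^\psi=\int_\R\psi(\xi)\big(\theta\xi+(1-\theta)u\big)X\,d\xi .
\]
Let $(\eta_\xi,q_\xi)$ be the pair generated by $\psi=(\,\cdot\,-\xi)_+$, and define the distribution
\[
\mathfrak m=-\pa_t\eta_\xi-\pa_xq_\xi
\]
in the variables $(t,x,\xi)$. It is nonnegative by \eqref{EI}, and is therefore a measure. Since $\pa_\xi^2\eta_\xi=X$ and $\pa_\xi^2q_\xi=(\theta\xi+(1-\theta)u)X$, equation \eqref{kinetic} holds.

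Let $0\le\zeta\in C^1_c((0,\infty)\times\R)$, and let $\psi\in C^2$ satisfy $\psi(0)=\psi'(0)=0$ and $0\le\psi''\le1$, with $\psi''$ compactly supported. Affine functions produce no entropy, so
\[
\int\zeta(t,x)\psi''(\xi)\,d\mathfrak m
=\iint\big(\eta^\psi\pa_t\zeta+q^\psi\pa_x\zeta\big)\,dx\,dt
\le C\iint_{{\rm supp}\,\zeta}\rho N^3\,dx\,dt,
\]
where $C$ does not depend on $\psi$. Letting $\psi''$ increase to $1$ shows that $\mathfrak m(Q\times\R)<\infty$ for every compact $Q\subset(0,\infty)\times\R$.
\end{proof}

\end{document}
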